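# Almost Einstein manifolds without Ricci flow: codimension four and the L² curvature bound

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $(M_i^n,g_i,p_i)$, $n\ge3$, be complete Riemannian manifolds with
$$\mathrm{Ric}\ge-(n-1),\qquad \operatorname{vol}B_1(p_i)\ge\mathsf v>0,$$
converging in the pointed Gromov–Hausdorff sense to $(X,d,p)$. Let $\mathcal R\subset X$ be the set of points whose tangent cones are $\mathbb R^n$, and let $\mathcal S=X\setminus\mathcal R$. Let $\lambda_i\to\lambda$, with $|\lambda_i|\le n-1$. We consider two notions of an almost Einstein sequence.

**(A)** $\int_{B_R(p_i)}|\mathrm{Ric}-\lambda_ig_i|\to0$ for every $R$.

**(B)** (Tian–Wang.) $M_i$ is closed, $\mathrm{Ric}\ge-1$, $|\lambda_i|\le1$, the flow $\partial_tg=-\mathrm{Ric}+\lambda_ig$ starting at $g_i$ exists on $[0,1]$, and $\int_0^1\int_{M_i}|\mathrm{Scal}-n\lambda_i|\to0$.

**Theorem 1.** Assume either (A) or (B). Then:

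1. $\mathcal R$ is open and is a smooth Riemannian manifold with $\mathrm{Ric}=\lambda g$. Any two of its points are joined by a minimizing geodesic in $\mathcal R$. Singular points have volume density at most $1-\delta_0(n)$.
2. $\mathcal S$ is empty if $n=3$. If $n\ge4$, it is $(n-4)$-rectifiable, and for $0<r\le1$,
$$\mathcal H^{n-4}(\mathcal S\cap B_R(p))+r^{-4}\mathcal H^n(B_r(\mathcal S)\cap B_R(p))\le C(n,\mathsf v,R).$$
3. $\displaystyle\int_{\mathcal R\cap B_R(p)}|\mathrm{Rm}|^2\le C(n,\mathsf v,R)$.

### Previous results

Under (B), Tian and Wang [TW] proved part 1, $\dim\mathcal S\le n-2$, and $L^q$ curvature bounds for $q<1$. For Kähler manifolds satisfying both (B) and a global form of (A), they obtained $\dim\mathcal S\le n-4$ and $q<2$.

Under a pointwise two-sided Ricci bound, codimension four is due to Cheeger–Naber [CN], and the analogues of parts 2 and 3 are due to Jiang–Naber [JN]. The regularity theory for integral Ricci bounds [PW, TZ] needs an exponent greater than $n/2$.

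Bamler [B2] proved codimension four for noncollapsed limits of Ricci flows, away from the initial time. Antonelli–Székelyhidi [AS] recently proved $C^{1,\alpha}$ regularity of $\mathcal R$ for noncollapsed RCD spaces that are already known to be smooth, with bounded Ricci curvature, outside a closed set of Assouad codimension greater than two.

### What is new

The main result is case (A), which requires neither a Ricci flow nor a Kähler structure. To my knowledge even part 1 is new in this case. The difficulty is that (A) allows curvature to concentrate on asymptotically dense sets, so no open subset of $X$ is known in advance to be smooth.

For example, (A) holds if $\mathrm{Ric}\ge\lambda_ig_i$ and $\int(\mathrm{Scal}-n\lambda_i)\to0$. Tian and Wang asked whether the flow in (B) exists automatically in the Riemannian setting. We do not answer that question, but we show that their structure theorem does not need the flow.

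In case (B), Theorem 1 improves codimension two to four, and $q<1$ to $q=2$. This case uses Bamler's estimates.

All three exponents are optimal:

- Kummer degenerations, multiplied by flat tori, show that codimension four and the uniform $L^2$ bound cannot be improved.
- Smoothings of a two-dimensional cone, multiplied by $\mathbb R^{n-2}$, have $\mathrm{Ric}\ge0$ and $\int_{B_R}|\mathrm{Ric}|^q\to0$ for every $q<1$. So $L^1$ cannot be replaced by $L^q$, $q<1$, in (A).

### Method

The core is Theorem 4.3, a decay estimate for harmonic coordinates whose error is linear in the $L^1$ norm of the Ricci curvature. The Bianchi identity forces the Hessian energy of the coordinates either to spread out or to concentrate along codimension-two planes. In the second case, a Gauss–Bonnet identity shows that it is paid for by Ricci curvature.

Several ingredients are borrowed. Gauss–Bonnet arguments on slices go back to [CCT], inequality (3.1) is from [CN], and the blow-up of matrix measures follows Ambrosio–Soner [AmS].

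## 2. Harmonic charts

In Sections 2–5, $C$ depends only on $n$. The parameter $\varepsilon$ is always chosen last. We write $\operatorname{av}$ for an average, $D_s$ for a Euclidean ball, and $tB$ for a concentric dilate.

Let $(M,g)$ be complete with $\mathrm{Ric}\ge-\sigma g$, where $\sigma>0$. Using the operator norm, put
$$\rho(U)=\int_U(|\mathrm{Ric}|-\sigma)_+.$$
For a vector-valued harmonic function $u$, let $G(u)^{ab}=\langle\nabla u^a,\nabla u^b\rangle$ and $A(u)=\frac12\Delta G+\sigma G$. Bochner's formula gives
$$A(u)^{ab}=\langle\nabla^2u^a,\nabla^2u^b\rangle+(\mathrm{Ric}+\sigma g)(\nabla u^a,\nabla u^b).\tag{2.1}$$
Thus $A(u)$ is positive semidefinite.

For a harmonic embedding $u$ into $\mathbb R^n$ and a ball $B=B_r(x)$, define
$$G_B=\operatorname{av}_BG(u),\qquad u_B=G_B^{-1/2}(u-u(x)),\qquad \mu_B=(\operatorname{tr}A(u_B)+\sigma)\,d\mathrm{vol},$$
$$E(B)=\mu_B(B),\qquad e(B)=r^{2-n}E(B),\qquad \operatorname{osc}(B)=\operatorname{av}_B|G(u_B)-I|^2.$$

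A harmonic embedding $u:B_{30}(p)\to\mathbb R^n$ is an **$\varepsilon$-chart** if every $B=B_r(x)$ with $x\in B_1(p)$ and $r\le20$ satisfies:

- $G(u_B)\le4I$ on $B$, and $e(B)\le\varepsilon$;
- $u_B$ changes distances between points of $B$ by at most $\varepsilon r$;
- $|\operatorname{vol}B-\omega_nr^n|\le\varepsilon r^n$.

The following is the Cheeger–Colding splitting theory [CC], combined with the transformation and canonical Reifenberg theorems [CJN, §7].

**Fact 2.1.** For each $\varepsilon>0$ there is $\delta>0$ such that, if $\sigma\le\delta^3$:

1. An $\varepsilon$-chart exists whenever $\operatorname{vol}B_{1/\delta}(p)\ge(1-\delta)\omega_n\delta^{-n}$.
2. A harmonic map $u:B_{1/\delta}(p)\to\mathbb R^n$ with $\operatorname{av}_{B_R(p)}|G-I|\le\delta$ for $1\le R\le1/\delta$ restricts to an $\varepsilon$-chart.

Fix an $\varepsilon$-chart. Apart from explicit dilates, balls will lie in $B_1(p)$ and have radius at most one. To **normalize** $B$ means to rescale its radius to one and replace $u$ by $u_B$. We then write $G,A,\mu,E$ for the corresponding quantities, and set $h=G-I$ and $J=\sqrt{\det G}$.

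On a normalized ball, (2.1) and the Poincaré inequality give
$$|\nabla G|^2+|\Delta G|\le C(\operatorname{tr}A+\sigma),\qquad \operatorname{osc}(B)\le CE.$$
Consequently, a ball $B'\subset B$ of radius $s$ satisfies the *slow variation* estimate
$$|G_{B'}-I|\le Cs^{-n/2}\sqrt E.\tag{2.2}$$
Since $\operatorname{tr}A(u_{B'})=\operatorname{tr}(G_{B'}^{-1}A)$, the measures $\mu_{B'}$ and $\mu_B$ agree up to a factor $L$ whenever $G_{B'}$ and $G_B$ do. We use this without further mention.

The image $u(B)$ contains $D_{0.95}$. We regard $\phi\in C_c^\infty(D_{0.9})$ as a function on $B$ through the coordinates $y=u$. Then $\Delta\phi=G^{ab}\partial_a\partial_b\phi$ is bounded, and $dy=J\,d\mathrm{vol}$.

On a normalized ball write $G=H+V$, where $H$ is harmonic and $V=V_B\in W_0^{1,2}(B)$. For $0<\eta\le1/10$, set
$$\mathcal B_\eta=\mathcal B_\eta(B)=\{x\in\tfrac1{10}B:|h(x)|>\eta\}.$$

**Lemma 2.2.** Let $B$ be normalized. If $B'\subset\frac34B$ has radius $s$, and $\varepsilon$ is small in terms of a lower bound for $s$, then
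$$\operatorname{osc}(B')\le Cs^2E.\tag{2.3}$$
If $\varepsilon\le\varepsilon(\eta)$, then for $t\le1/10$,
$$\int_{B/10}|\nabla V|^2\le C(\eta E+\mu(\mathcal B_\eta)),\qquad \mu(tB)\le C\big(t^nE+\eta E+\mu(\mathcal B_\eta)+\rho(B)\big).\tag{2.4}$$

*Proof.* The maximum principle bounds $H$ and $V$. Energy minimality and interior gradient estimates give $|H-I|+|\nabla H|\le C\sqrt E$ on $\frac34B$. Testing $\Delta V=\Delta G$ with truncations gives
$$\int_{\{|V^{ab}|<t\}}|\nabla V^{ab}|^2\le CtE\qquad(t>0).\tag{2.5}$$
By Sobolev's inequality, $\operatorname{vol}\{|V^{ab}|\ge t\}\le C(E/t)^{n/(n-2)}$. As $V$ is bounded, $\int|V|^2\le CE^{n/(n-1)}$. Hence
$$\operatorname{av}_{B'}|G-G_{B'}|^2\le Cs^2E+Cs^{-n}E^{n/(n-1)},$$
which gives (2.3).

On $\frac1{10}B\setminus\mathcal B_\eta$ we have $|V|<2\eta$, so (2.5) applies there. On $\mathcal B_\eta$ use $|\nabla V|^2\le2|\nabla G|^2+CE$ and $\operatorname{vol}\mathcal B_\eta\le C\varepsilon/\eta^2$. This proves the first inequality in (2.4).

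The identity
$$2\nabla^2u^a(\nabla u^b,\nabla u^c)=\langle\nabla G^{ab},\nabla u^c\rangle+\langle\nabla G^{ac},\nabla u^b\rangle-\langle\nabla G^{bc},\nabla u^a\rangle\tag{2.6}$$
gives $|\nabla^2u|^2\le C(E+|\nabla V|^2)$ on $\frac1{10}B\setminus\mathcal B_\eta$. The second inequality now follows from (2.1) and $\sigma\le CE$. ∎

By (2.4), we can fix $\theta=\theta(n)\le10^{-n}$ such that every ball of radius $r$ satisfies
$$e(\theta B)\le\tfrac\theta2e(B)+Cr^{2-n}\big(\eta E(B)+\mu_B(\mathcal B_\eta)+\rho(B)\big).\tag{2.7}$$

For a Euclidean vector field $\xi$, put $S(\xi)=\partial\xi-\frac12(\operatorname{div}\xi)I$.

**Lemma 2.3 (approximate Bianchi identity).** Let $B$ be normalized, $|y|\le1/8$, $s\le1/4$, and $\xi\in C_c^\infty(D_s(y);\mathbb R^n)$. If $\varepsilon$ is small in terms of a lower bound for $s$, then
$$\Big|\int_BA:S(\xi)\Big|\le Cs^{n+2}\|\partial^3\xi\|_\infty E.$$

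*Proof.* First take $\xi$ supported in $D_{0.9}$ with $\|\partial^3\xi\|_\infty\le1$, and let $\zeta$ be its Euclidean Laplacian. Integration by parts gives
$$\int A:S(\xi)=\tfrac12\int h:S(\zeta)+O(\operatorname{osc}(B)+\sigma).$$
Harmonicity of $u$ gives $\int G^{ab}\partial_a\zeta_b=0$. Also $\int J\operatorname{div}\zeta=0$. Thus
$$\int h:\partial\zeta=\int(J-1)\operatorname{div}\zeta.$$
Since $J-1=\frac12\operatorname{tr}h+O(|h|^2)$, we obtain $|\int A:S(\xi)|\le C(\operatorname{osc}(B)+\sigma)$.

Apply this estimate on $B'=B_{2s}(u^{-1}(y))$, and use (2.3) and $\sigma\le CE$. By (2.2), changing from $u_{B'}$ back to $u-y$ costs at most $C(s)\|\partial^3\xi\|_\infty E^{3/2}$, which is absorbed for small $\varepsilon$. ∎

**Lemma 2.4.** Given $K\ge0$, if $\varepsilon\le\varepsilon(K)$ and $B$ is normalized, then
$$\int_{B/2}|h|^2J^{-K}\le C(K)\operatorname{osc}(B),\qquad\int_{B/2}J^{-K}\le C(K).$$

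*Proof.* For $m\ge1$, let $Y_m=\{J<2^{-m}\}\cap(\frac12+2^{-m})B$. Then $\operatorname{vol}Y_1\le C\operatorname{osc}(B)$.

For $x\in Y_{m+1}$, choose $B'=B_s(x)$ with $s\le1/4$ and $\sqrt{\det G_{B'}}=2^{-m-1/2}$. Iterating (2.2) gives $\sqrt{\det G_{B'}}\ge s^{C\sqrt\varepsilon}$, so $s\le2^{-m-10}$.

By Chebyshev's inequality, $2^{-m-1}<J<2^{-m}$ on $5B'$ outside a set of volume $C\varepsilon\operatorname{vol}B'$. Therefore
$$\operatorname{vol}(Y_{m+1}\cap5B')\le C\varepsilon\operatorname{vol}(Y_m\cap B').$$
Vitali's lemma gives $\operatorname{vol}Y_{m+1}\le C\varepsilon\operatorname{vol}Y_m$. Sum over $m$. ∎

## 3. Planar concentration forces Ricci curvature

Call $B$ **active** if $e(10B)\le2e(\theta B)$. For an open set $U\subset B_1(p)$, define
$$\mathcal P(U)=\sup\Big\{\sum E(B_l):B_l\subset U\text{ are disjoint active balls}\Big\}.$$
This set function is superadditive on disjoint sets. It is finite, because $u$ is a smooth embedding and hence $E(B)\le C(M,u)\operatorname{vol}B$.

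Let $B$ be normalized. Let $v=\Pi u$, where $\Pi:\mathbb R^n\to\mathbb R^{n-2}$ is linear and $\Pi\Pi^t=I$. Define
$$j=\sqrt{\det G(v)},\qquad E_v=\int_B(\operatorname{tr}A(v)+\sigma)\le E.$$
Let $P$ be the orthogonal projection onto the span of the $\nabla v^a$. Fix a cutoff $0\le\phi\le1$ in the coordinates $u$, supported in $\frac14B$ and equal to one on $\frac18B$.

**Lemma 3.1.** For small $\varepsilon$,
$$\int_{B/2}\big(j|\nabla P|^2+|\Delta j|\big)\le C(E_v+\operatorname{osc}(B)),\tag{3.1}$$
$$\int\phi\,\frac{|\nabla j|^2}{j}\le C(E+\mathcal P(B)).\tag{3.2}$$

*Proof.* Write $dv^1\wedge\dots\wedge dv^{n-2}=j\hat\omega$. Apply the rough Laplacian, use $\Delta dv^a=\mathrm{Ric}(dv^a)$, and pair with $\hat\omega$. The result is
$$\Delta j=j|\nabla\hat\omega|^2+j\operatorname{tr}(P\,\mathrm{Ric})+O(|\nabla^2v|^2)\ge\tfrac12j|\nabla P|^2-C(|\nabla^2v|^2+\sigma).$$
Let $\phi_1$ be a coordinate cutoff equal to one on $\frac12B$. Since $j-1=\frac12\operatorname{tr}(G(v)-I)+O(|h|^2)$,
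$$\int\phi_1\Delta j=\int(j-1)\Delta\phi_1\le E_v+C\operatorname{osc}(B).$$
These two inequalities prove (3.1).

Next, $\Delta(j\log j-j+1)=\log j\,\Delta j+|\nabla j|^2/j$, and $0\le j\log j-j+1\le C|h|^2$. Since $j\le C$, it follows that
$$\int\phi\frac{|\nabla j|^2}{j}\le CE+C\sum_{m\ge2}\int_{\{j<2^{-m}\}\cap B/4}|\Delta j|.\tag{3.3}$$

Fix $x\in\frac14B$ with $j(x)<2^{-m}$, and put $j_s=\sqrt{\det\operatorname{av}_{B_s(x)}G(v)}$. This is close to one at $s=1/100$ and tends to $j(x)$ as $s\to0$. So there is an interval $[s_1,s_2]\subset(0,1/100)$ on which $2^{-m}\le j_s\le2^{1-m}$, with these two values attained at the endpoints.

We claim that $B_s(x)$ is active for some $s\in[s_1,s_2]$. Otherwise, setting $t_l=10s_2(\theta/10)^l$, we would have $e(B_{t_l}(x))\le2^{-l}\varepsilon$ up to the first $l$ with $t_l<10s_1$. Summing (2.2) over these scales would give $\log(j_{s_2}/j_{s_1})\le C\sqrt\varepsilon<\log2$, a contradiction.

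Vitali's lemma now gives disjoint active balls $B_l\subset B$ of this kind whose fivefold dilates cover $\{j<2^{-m}\}\cap\frac14B$. On $10B_l$, the map $(\operatorname{av}_{10B_l}G(v))^{-1/2}v$ is, up to translation, an orthogonal projection of $u_{10B_l}$. Applying (3.1) to it and using activity, we get
$$\int_{5B_l}|\Delta j|\le C2^{-m}E(10B_l)\le C2^{-m}E(B_l).$$
The $m$th term in (3.3) is therefore at most $C2^{-m}\mathcal P(B)$. ∎

Call $B$ **$\kappa$-planar** if, after normalization, there is a $\Pi$ such that
$$E(5B)\le120^nE(\tfrac18B),\qquad\operatorname{osc}(B)\le\kappa E,\qquad E_v\le\kappa E.$$

**Proposition 3.2.** If $\kappa\le\kappa_0(n)$ and $\varepsilon$ is small, every $\kappa$-planar ball satisfies
$$E(5B)\le C\rho(B)+C\sqrt\kappa\,\mathcal P(B).$$

*Proof.* Normalize and rotate so that $v=(u^1,\dots,u^{n-2})$. Let $e_1,\dots,e_n$ be the Gram–Schmidt frame of the $\nabla u^l$. In this proof $a\le n-2$ and $\alpha\in\{n-1,n\}$. Put
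$$Z=\sum_\alpha\big(\nabla_{e_\alpha}e_\alpha-(\operatorname{div}e_\alpha)e_\alpha\big),\qquad\tau=\langle\nabla e_{n-1},e_n\rangle.$$

*Step 1: a divergence identity.* Every vector field $Y$ satisfies
$$\operatorname{div}(\nabla_YY-(\operatorname{div}Y)Y)=\mathrm{Ric}(Y,Y)+\operatorname{tr}((\nabla Y)^2)-(\operatorname{div}Y)^2.$$
We have
$$\nabla e_{n-1}=\tau\otimes e_n+P\nabla e_{n-1},\qquad\nabla e_n=-\tau\otimes e_{n-1}+P\nabla e_n,$$
with $|P\nabla e_\alpha|\le|\nabla P|$. Moreover,
$$\sum_a\langle\nabla_{e_a}e_\alpha,e_a\rangle=-e_\alpha(\log j).$$
To check this at a point, make a constant linear change of $v$ so that $\nabla v^a=e_a$ there. Both sides then equal $-\sum_a\nabla^2v^a(e_a,e_\alpha)$.

In $\operatorname{div}Z$ the terms quadratic in $\tau$ cancel. Also $P[e_{n-1},e_n]=0$, since both fields are tangent to the level sets of $v$. We obtain
$$\operatorname{div}Z=\sum_\alpha\mathrm{Ric}(e_\alpha,e_\alpha)+2\tau(e_n)e_{n-1}(\log j)-2\tau(e_{n-1})e_n(\log j)+O(|\nabla P|^2),$$
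$$Z=2\tau(e_{n-1})e_n-2\tau(e_n)e_{n-1}+O(|\nabla P|).$$
Thus $\tau$ cancels completely from $\operatorname{div}(jZ)$:
$$\operatorname{div}(jZ)=j\sum_\alpha\mathrm{Ric}(e_\alpha,e_\alpha)+O\big(j|\nabla P|^2+|\nabla j||\nabla P|\big).$$
Lemma 3.1, Cauchy–Schwarz and $\sigma\le CE_v$ give
$$\int\phi\operatorname{div}(jZ)\le C\rho(B)+C\sqrt\kappa\,(E+\mathcal P(B)).\tag{3.4}$$

*Step 2: the left side of (3.4).* Write $e_i=\sum_lc_{il}\nabla u^l$. The matrix $c$ is a smooth function of $G$, and $c(I)=I$. Since $u$ is harmonic,
$$Z=\sum_{\alpha,l}\big(c_{\alpha l}\nabla_{e_\alpha}\nabla u^l+e_\alpha(c_{\alpha l})\nabla u^l-\langle\nabla c_{\alpha l},\nabla u^l\rangle e_\alpha\big).$$
It follows that, for some $K=K(n)$,
$$jZ(\phi)=\tfrac12\sum_\alpha\langle\nabla G^{\alpha\alpha},\nabla\phi\rangle+J\sum_{\alpha,l}(\partial_\alpha c_{\alpha l}\,\partial_l\phi-\partial_lc_{\alpha l}\,\partial_\alpha\phi)+O(|h|J^{-K}|\nabla^2u|).$$
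Indeed, the left side and the explicit terms are linear in $\nabla^2u$. Their coefficients are smooth in $G$ and bounded by $CJ^{-K}$, and the two sides agree when $G=I$.

The second sum is a sum of Jacobians, and it integrates to zero because $J\,d\mathrm{vol}=dy$. By Lemma 2.4, the error integrates to $O(\sqrt{E\operatorname{osc}(B)})$. Hence
$$\int\phi\operatorname{div}(jZ)=\int\phi\sum_\alpha A^{\alpha\alpha}+O(\sqrt\kappa E).$$
Together with (3.4) and $E_v\le\kappa E$, this yields
$$E(\tfrac18B)\le C\rho(B)+C\sqrt\kappa\,(E+\mathcal P(B)).$$
Finally, $E\le2E(5B)\le CE(\frac18B)$, so the term $C\sqrt\kappa E$ can be absorbed. ∎

## 4. The decay estimate

Away from planar balls, the energy spreads out in the following sense.

**Lemma 4.1.** For each $\kappa>0$ there are $\beta\in(0,1/100)$ and $\varepsilon>0$ with the following property. Let $B$ be normalized, and let $\{x_l\}\subset\frac1{10}B$ be $\beta/10$-separated. Suppose that no $x_l$ lies in a $\kappa$-planar ball $B'\subset B$ of radius at least $\beta$. Then
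$$\sum_l\beta^{2-n}\mu(B_\beta(x_l))^2\le E^2/100.$$

*Proof.* Otherwise there are counterexamples with $\beta_i\to0$, and with $\varepsilon_i\to0$ as fast as we wish. Push $\mu/E$ and $A\,d\mathrm{vol}/E$ forward from $B$ by $u$, obtaining $m_i$ and $\mathbf A_i$. Pass to weak limits $m$ and $\mathbf A$. Then
$$\mathbf A\ge0,\qquad0\le m-\operatorname{tr}\mathbf A\le C\,dy.$$
We may assume that the sets $\{u(x_l)\}$ converge to a compact set $F\subset\overline D_{1/10}$.

*Step 1: points of positive density.* Choose a smooth nonincreasing $\psi$ equal to one on $[0,1/4]$ and zero on $[0.9,\infty)$. Define
$$\Phi_i(y,s)=s^{2-n}\int\psi(|z-y|^2/s^2)\,dm_i(z),$$
and define $\Phi$ in the same way from $m$. Put $w=z-y$ and $\xi=\psi(|w|^2/s^2)w$. Then
$$A:S(\xi)=-\tfrac12\big((n-2)\psi+2\psi'|w|^2/s^2\big)\operatorname{tr}A+2\psi'A(w,w)/s^2.$$
Since $\psi'\le0$ and $A\ge0$, Lemma 2.3 gives
$$s\,\partial_s\Phi_i(y,s)\ge-Cs^2\qquad(|y|\le1/8,\ \beta_i\le s\le1/4).$$
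In particular, $\Theta(y)=\lim_{s\to0}\Phi(y,s)$ exists and is bounded.

For $x\in B_{\beta_i}(x_l)$ and fixed $s$, we have
$$\beta_i^{2-n}\mu(B_{\beta_i}(x_l))/E\le C\Phi_i(u(x),6\beta_i)\le C(\Phi_i(u(x),s)+s^2).$$
Integrate against $\mu/E$ and sum over $l$, using bounded overlap. Let $i\to\infty$ and then $s\to0$. We obtain
$$\tfrac1{100}\le C\int_F\Theta\,dm.$$
Thus there is $y\in F$ with $\Theta(y)>0$ that is an $m$-Lebesgue point of $d\mathbf A/dm$. Let $\mathsf a$ be the value of this derivative at $y$.

*Step 2: the matrix $\mathsf a$ has rank two.* Blow up at $y$, with mass normalization $s^{2-n}$. Along a subsequence, $m$ converges to a measure $m_0$ with $m_0(D_t)\ge c\Theta(y)t^{n-2}$ for all $t$, and $\mathbf A$ converges to $\mathsf a\,m_0$. We have $\mathsf a\ge0$ and $\operatorname{tr}\mathsf a=1$.

The error in Lemma 2.3 vanishes under this blow-up, so
$$(\mathsf a-\tfrac12I)\nabla m_0=0.$$
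Thus $m_0$ is invariant under translations in the range of $\mathsf a-\frac12I$. If this range has dimension $d$, then $m_0(D_t)=O(t^d)$ as $t\to0$, which forces $d\le n-2$. So $1/2$ is an eigenvalue of $\mathsf a$ of multiplicity at least two. Positivity and $\operatorname{tr}\mathsf a=1$ now give $\dim\ker\mathsf a=n-2$.

*Step 3: a planar ball.* Let $\Pi$ be the projection onto $\ker\mathsf a$. As $s\to0$,
$$\operatorname{tr}(\Pi\mathbf A\Pi^t)(D_{2s}(y))=o(s^{n-2}),\qquad\limsup\frac{m(D_{6s}(y))}{m(D_{s/10}(y))}\le120^{n-2}.$$
Fix a small $s$, and let $B'=B_s(x_{l_i})$, where $u(x_{l_i})\to y$. For large $i$, we have $e(B')\ge c\Theta(y)E$, while $\operatorname{osc}(B')+\sigma s^2\le Cs^2E$. Also $G_{B'}\to I$. Thus $B'$ is $\kappa$-planar, a contradiction. ∎

**Lemma 4.2.** If $\varepsilon\le\varepsilon(\eta)$, then
$$\mu_B(\mathcal B_\eta)\le C\rho(B)+C\eta\,(E(B)+\mathcal P(B)).$$

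*Proof.* Normalize $B$. Take $\kappa=\min(\eta^2,\kappa_0)$, and take $\beta$ from Lemma 4.1. Let $\mathcal T$ be the union of the $\kappa$-planar balls $B'\subset B$ with $|G_{B'}-I|\le1/4$. Vitali's lemma, Proposition 3.2 and superadditivity give
$$\mu(\mathcal T)\le C\rho(B)+C\eta\mathcal P(B).$$

Set $r_k=\beta^k/2$ and $G_k(x)=G_{B_{r_k/2}(x)}$. Define the decreasing sets
$$F_k=\{x\in\tfrac1{10}B\setminus\mathcal T:|G_l(x)-I|\le\eta\text{ for all }l\le k\}.$$
Choose a maximal $r_k/10$-separated set $N_k\subset F_k$, and put
$$Q_k=\sum_{x\in N_k}r_k^{2-n}\mu(B_{r_k}(x))^2.$$

Let $x\in N_k$. By (2.2), every ball $B'\subset B_{r_k}(x)$ of radius at least $\beta r_k$ has $|G_{B'}-I|\le1/4$. If such a ball is $\kappa$-planar, it therefore misses $N_{k+1}$. So Lemma 4.1 applies in $B_{r_k}(x)$ to $N_{k+1}\cap B_{r_k/10}(x)$. The normalized measure there is within a factor two of $\mu$. Summing over $x$ gives $Q_{k+1}\le Q_k/4$, and hence $Q_k\le C4^{-k}E^2$.

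By the Poincaré inequality,
$$|G_{k+1}(x)-G_k(x)|^2\le C(\beta)r_k^{2-n}\mu(B_{r_k/2}(x)).$$
Thus $\int_{F_k}|G_{k+1}-G_k|^2\,d\mu\le C(\beta)Q_k$.

For $x\in\mathcal B_\eta\setminus\mathcal T$, we have $|G_0(x)-I|\le\eta/2$ and $G_k(x)\to G(x)$. Therefore
$$\eta/2\le\sum_k1_{F_k}(x)\,|G_{k+1}(x)-G_k(x)|.$$
Taking $L^2(\mu)$ norms gives $\mu(\mathcal B_\eta\setminus\mathcal T)\le C(\beta)\eta^{-2}E^2$. This is at most $\eta E$ for small $\varepsilon$. ∎

**Theorem 4.3.** For every $0<\eta\le\eta_0(n)$ there is $\varepsilon>0$ such that, in every $\varepsilon$-chart, every ball $B=B_r(x)\subset B_1(p)$ with $r\le1$ satisfies
$$e(\theta B)\le\theta\,e(B)+Cr^{2-n}\int_B(|\mathrm{Ric}|-\sigma)_+,\tag{4.1}$$
$$\mu_B(\mathcal B_\eta)+\int_{B/10}|\nabla V_B|^2\le C\eta E(B)+C\rho(B).\tag{4.2}$$

*Proof.* An active ball satisfies $e(B)\le4\cdot10^{n-2}e(\theta B)$. For small $\eta$, (2.7) and Lemma 4.2 therefore give
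$$E(B)\le\tfrac12\mathcal P(B)+C\rho(B)$$
for every active $B$. Summing over disjoint active balls gives $\mathcal P(U)\le\frac12\mathcal P(U)+C\rho(U)$. Since $\mathcal P(U)$ is finite, $\mathcal P(U)\le C\rho(U)$. Insert this in Lemma 4.2, and then use (2.4) and (2.7). ∎

## 5. Smoothness of the regular set

**Proposition 5.1.** There are $\delta_0,c>0$, depending only on $n$, with the following property. Under (A) or (B), suppose that $r\le\delta_0$ and $\mathcal H^n(B_r(x))\ge(1-\delta_0)\omega_nr^n$. Then $B_{cr}(x)$ is smooth, with $\mathrm{Ric}=\lambda g$ and $|\mathrm{Rm}|\le Cr^{-2}$.

*Proof.* Case (B) is proved in [TW, §5.1]. Assume (A), and take $\sigma=n-1$. Then $\rho_i\to0$ on bounded sets. After rescaling, Fact 2.1 gives $\varepsilon$-charts $u_i$ centered at points converging to $x$. Normalize their unit balls, and pass to a uniform limit $u$.

*Step 1: a Hölder metric.* Iterating (4.1) gives
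$$\limsup_i e(B_s(x_i'))\le C\varepsilon s$$
whenever $x_i'\to x'\in B_{1/2}(x)$ and $s\le1/2$. Pass to a subsequence along which all the averages $G_{B_s(x_i')}$ converge. By (2.2), their limits converge as $s\to0$, at rate $C\sqrt{\varepsilon s}$, to a $C^{1/2}$ matrix function $\bar G$ with $|\bar G-I|\le C\sqrt\varepsilon$. Moreover,
$$\limsup_i\operatorname{av}_{B_s(x_i')}|G(u_i)-\bar G(x')|^2\le C\varepsilon s.\tag{5.1}$$

By the distance condition for charts, $u$ is bi-Lipschitz on $B_{1/8}(x)$. By (5.1) and Fact 2.1(2), the maps $u_i$, rescaled at $(x_i',s)$, are $\varepsilon(s)$-charts for large $i$, where $\varepsilon(s)\to0$ as $s\to0$. Consequently,
$$\frac{|\bar G(x')^{-1/2}(u(x'')-u(x'))|}{d(x',x'')}\to1\qquad\text{as }x''\to x'.$$
Comparing lengths of Lipschitz curves shows that $d$ is locally the distance of the Riemannian metric $\bar G^{-1}$.

*Step 2: no energy is lost.* Work in coordinates on $D_{1/20}$, and write $G_i=G(u_i)$. By (5.1) and Lemma 2.4, $G_i^{\pm1}$ and $J_i^{\pm1}$ converge in $L^{100}(dy)$. Put
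$$\mathcal D_iw=J_i^{-1/2}G_i^{1/2}\partial w,$$
so that $|\mathcal D_iw|^2dy=|\nabla w|^2d\mathrm{vol}$. Define $\mathcal D$ in the same way from $\bar G$.

Suppose $w_i\to w$ in $L^1$ with bounded energies. Then $\partial w_i$ is bounded in $L^{3/2}$, and $\mathcal D_iw_i\rightharpoonup\mathcal Dw$ in $L^2$. In particular, $\bar G\in W^{1,2}$.

If the $w_i$ are also harmonic and converge uniformly, then $w$ is weakly harmonic and the convergence is locally strong. Indeed,
$$\int\phi|\mathcal D_iw_i|^2dy=-\int w_i\,\mathcal D_i\phi\cdot\mathcal D_iw_i\,dy\to-\int w\,\mathcal D\phi\cdot\mathcal Dw\,dy=\int\phi|\mathcal Dw|^2dy.$$

Fix $\eta$. By Step 1, we can choose $s$ so small that (4.2) applies with this $\eta$ on balls $B$ of radius $s$, for large $i$. Cover a compact subset $\Omega$ of the coordinate domain by finitely many balls $\frac1{20}B$, with the balls $B$ having bounded overlap. On each of them, the harmonic parts of $G_i$ converge strongly along a subsequence. Summing (4.2) gives
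$$\limsup_i\Big(\int_\Omega|\mathcal D_iG_i-\mathcal D\bar G|^2dy+\int_{\Omega\cap\{|G_i-I|>1/2\}}|\nabla^2u_i|^2d\mathrm{vol}\Big)\le C\eta.$$
Since $\eta$ is arbitrary, both terms tend to zero.

*Step 3: the equation.* By (2.6), $\langle\nabla^2u_i^a,\nabla^2u_i^b\rangle=\mathcal Q^{ab}(G_i,\partial G_i)$, where $\mathcal Q$ is smooth in $G$ and quadratic in $\partial G$. Step 2 shows that $J_i^{-1}\mathcal Q(G_i,\partial G_i)$ converges in $L^1_{\rm loc}$ to the corresponding expression in $\bar G$. By (A), Bochner's formula passes to the limit:
$$\tfrac12\partial_c(\bar J^{-1}\bar G^{cd}\partial_d\bar G^{ab})=\bar J^{-1}\big(\mathcal Q^{ab}(\bar G,\partial\bar G)+\lambda\bar G^{ab}\big).$$
Hölder continuous $W^{1,2}$ solutions of such elliptic systems with quadratic growth are smooth, with interior estimates [G, Chapter VI]. The limit coordinates are harmonic, so Bochner's formula for the smooth limit gives $\mathrm{Ric}=\lambda g$. ∎

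This proves part 1 of Theorem 1, except for convexity. By Colding–Naber [CoN], the density is continuous along the interior of a limit geodesic. If the endpoints are regular, the density equals one near them. The gap then forces it to equal one throughout.

## 6. Codimension four

Let $\mathfrak C$ be the class of noncollapsed limits satisfying (A) or (B) with $\mathrm{Ric}_{g_i}\ge-o(1)$ and $\lambda_i\to0$. A diagonal argument shows that $\mathfrak C$ contains all noncollapsed limits of the spaces in Theorem 1 under rescalings tending to infinity. In particular, it contains their iterated tangent cones.

**Lemma 6.1.** If $\mathbb R^{n-2}\times C(S^1_\ell)\in\mathfrak C$, where the circle has length $\ell\le2\pi$, then $\ell=2\pi$.

### Proof under (A)

We adapt the argument of [CN]. Suppose $\ell<2\pi$, and take harmonic splitting maps $v_i:B_2(p_i)\to\mathbb R^{n-2}$ converging to the projection.

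The slicing theorem [CN, Theorem 1.23] needs only a lower Ricci bound. It says that, outside a set of values $z\in D_1$ of measure $o(1)$, the following holds. For every $x\in v_i^{-1}(z)\cap B_1(p_i)$ and every small $r$, some linear transformation of $v_i$ is an $o(1)$-splitting map on $B_r(x)$.

Choose $\tau_i\to0$ with $\tau_i^{-1}\int_{B_2(p_i)}|\mathrm{Ric}|\to0$. Consider the set of $x\in B_1(p_i)$ for which
$$\int_{B_r(x)}|\mathrm{Ric}|>\tau_ir^{n-2}\quad\text{for some }r\le1/10.$$
By Vitali's lemma and the Lipschitz bound for $v_i$, its image has measure $o(1)$. Choose a good value $z_i\in D_{1/10}$ outside this image.

We need one observation about level sets. Suppose continuous maps $w_i$ converge to the projection of a noncollapsed limit $\mathbb R^{n-2}\times Y$, and $z_i\to z$. Then each $(z,q)$ is a limit of points of $w_i^{-1}(z_i)$. By density it suffices to treat regular $q$. In a sufficiently small $\varepsilon$-chart there, $w_i$ is close, relative to the scale, to an orthogonal projection. Brouwer's theorem on a transverse $(n-2)$-disc gives the required point.

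Fix $0<\delta_1<\min(\delta_0,1-\ell/2\pi)$. Let $r(x)\le1$ be the largest radius at which the Bishop–Gromov ratio is at least $1-\delta_1$. Choose $x_i\in v_i^{-1}(z_i)\cap\overline B_{1/2}(p_i)$ minimizing $r$ up to a factor two, and put $r_i=r(x_i)>0$. The observation shows that $r_i\to0$. Hence $x_i$ approaches the singular axis and stays away from $\partial B_{1/2}(p_i)$.

Rescale by $r_i^{-1}$ at $x_i$. By the choice of $z_i$, the new sequence satisfies (A) with $\lambda_i=0$. Its limit splits as $\mathbb R^{n-2}\times Y$, and the transformed maps converge to the projection.

By the observation and the choice of $x_i$, every ball of radius $1/2$ in this limit has volume ratio at least $1-\delta_1$. Proposition 5.1 shows that $Y$ is a smooth, complete, flat surface. It has quadratic area growth, so $Y=\mathbb R^2$. But the unit ball at the base point has volume ratio $1-\delta_1$, a contradiction. ∎

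### Proof under (B)

Suppose $\ell<2\pi$. Use coordinates $(z,\varrho,\vartheta)$ on the cone, and reparametrize the flows as unnormalized Ricci flows. Let $r_{\rm Rm}(x,t)$ be the largest $r$ such that $|\mathrm{Rm}|\le r^{-2}$ on the parabolic $r$-ball at $(x,t)$. We use three facts.

**(F1)** Every smooth local limit of the flows is scalar-flat, hence Ricci-flat. So $\mathrm{Ric}\to0$ smoothly inside noncollapsed parabolic balls of fixed size and bounded curvature.

**(F2)** By [TW, Theorem 3.1], there is $T>0$ such that, near $\Sigma=\{|z|\le1,\varrho=1\}$ and for $0<t\le2T$, the curvature is at most $C/t$ and balls of radius $\sqrt t$ are noncollapsed. The same holds near any compact subset of $\mathcal R$ for a shorter time. On such a subset, $g_i(t_0)$ converges smoothly to the flat metric for every sufficiently small $t_0>0$, compatibly with the convergence at time zero [TW, Theorem 4.1 and the proof of Proposition 5.2].

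**(F3)** Let $o_i\to o\in\Sigma$. For fixed $L$ and $0<t_0<T$,
$$\int_{t_0}^T\int_{B_t(o_i,L)}r_{\rm Rm}^{-7/2}\,d\mathrm{vol}_t\,dt\le C(t_0,L),\tag{6.1}$$
and this region is uniformly noncollapsed at small scales below $r_{\rm Rm}$.

To see (F3), recall that [B2, Theorem 2.28] bounds $\iint r_{\rm Rm}^{-q}$, for $0<q<4$, on $P^*$-parabolic balls with a lower Nash entropy bound. Scalar curvature is uniformly bounded below, and (F2) controls the geometry at $o_i$. By [B1, Theorem 8.1, Corollaries 5.11 and 9.6, Theorem 9.11], the region in (6.1) therefore has bounded entropy and is covered by boundedly many such balls. Noncollapsing is [B1, Theorem 6.1].

Let $L$ be the intrinsic diameter of $\Sigma$ plus ten. Fix a small $a>0$, and put $W=\{|z|<1,\ a<\varrho<2a\}$. For $x\in W$, let $\gamma_x$ be the union of the $\vartheta$-circle through $x$ and the radial segment from $x$ to $\Sigma$. Using (F2) at a time $t_0=t_0(a)<T/2$, regard these sets as subsets of $M_i$.

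Fix $s>0$ much smaller than the curvature radii on these curves at time $t_0$. Call $x$ *lost* if $r_{\rm Rm}$ reaches $s$ somewhere on $\gamma_x\times[t_0,T]$. Let $(y_x,t_x)$ be such a point with $t_x$ minimal.

Until $x$ is lost, (F1) and continuity in time show that $\gamma_x\subset B_t(o_i,L)$. They also show that the metric on the $cs$-neighborhood of $\gamma_x$ stays $C^1$-close to the flat metric, uniformly as $i\to\infty$.

Choose a maximal family of the points $y_x$ whose $cs$-balls at time $t_0$ are disjoint. Each gives a space-time box $B_{t_0}(y_x,cs)\times[t_x-cs^2,t_x]$ of volume at least $c's^{n+2}$, on which $r_{\rm Rm}\le Cs$. These boxes are disjoint, so by (6.1) there are at most $C(a)s^{3/2-n}$ of them.

The set of $x$ for which $\gamma_x$ meets a given $Cs$-ball has volume at most $C(a)s^{n-1}$. Hence the lost points have volume at most $C(a)s^{1/2}$. For small $s$ and large $i$, at least half of $W$ is not lost.

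If $x$ is not lost, its circle has length at most $Ca$ throughout $[t_0,T]$, and its holonomy stays close to rotation through $2\pi-\ell$. This forces $r_{\rm Rm}(x,t)\le C'a$ on $[T/2,T]$, with $C'$ independent of $a$. Otherwise, noncollapsing would place the circle in a small part of a controlled coordinate ball, where its holonomy would be close to the identity.

Now (6.1) on $[T/2,T]$ gives $a^2a^{-7/2}\le C$, with $C$ independent of $a$. This is false for small $a$. ∎

### Conclusion

A cone is *$k$-symmetric* if it splits off $\mathbb R^k$. A ball of radius $r$ is *$(k,\eta)$-symmetric* if it is $\eta r$-close in the Gromov–Hausdorff sense to the $r$-ball about a vertex of such a cone.

**Proposition 6.2.** Every $(n-3)$-symmetric cone in $\mathfrak C$ is $\mathbb R^n$.

*Proof.* Half-spaces are not noncollapsed limits [CC]. So by Lemma 6.1, every $(n-2)$-symmetric cone in $\mathfrak C$ is Euclidean.

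Let $\mathbb R^{n-3}\times C(Y)\in\mathfrak C$. Its tangent cones away from the spine are $(n-2)$-symmetric. By Proposition 5.1, $C(Y)$ is smooth and Ricci-flat away from its vertex. Thus $Y$ is the round $S^2$ or $\mathbb{RP}^2$. Bruè–Pigati–Semola [BPS] proved that $(n-3)$-symmetric cones that are noncollapsed Ricci limits are topological manifolds. This excludes $\mathbb{RP}^2$. ∎

**Corollary 6.3.** There is $\eta=\eta(n,\mathsf v,R)>0$ with the following property. If $x\in B_{R+1}(p)$, $s\le\eta$, and $B_{2s}(x)$ is $(n-3,2\eta)$-symmetric, then $B_s(x)\subset\mathcal R$ and $|\mathrm{Rm}|\le Cs^{-2}$ there.

*Proof.* Rescaled counterexamples with $\eta\to0$ converge to a member of $\mathfrak C$ whose ball of radius two is a ball in an $(n-3)$-symmetric cone. This cone is the tangent cone at the center, so it is Euclidean. Volume convergence and Proposition 5.1 give a contradiction. ∎

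If $n=3$, Proposition 6.2 shows that $X$ is smooth. It then has constant curvature, and Theorem 1 follows.

Let $n\ge4$. The quantitative stratum $S^k_\eta$ consists of the points at which no ball of radius less than one is $(k+1,\eta)$-symmetric. By [CJN, §1], it is $k$-rectifiable, has locally bounded $\mathcal H^k$-measure, and its $r$-neighborhood has locally volume at most $Cr^{n-k}$. After a fixed rescaling, Corollary 6.3 gives $\mathcal S\cap B_{R+1}(p)\subset S^{n-4}_\eta$. This proves part 2.

## 7. The L² bound

The estimate of [JN] does not apply to the $M_i$, which have no upper Ricci bound. We work directly on $X$. Let $k=n-4\ge0$. Constants may now depend on $n,\mathsf v,R$.

### A pointwise estimate

By Laplacian comparison, $\nu_x=(2n+Cd_x^2)\mathcal H^n-\Delta d_x^2$ is a nonnegative measure on $B_{100}(x)$. For a radial cutoff $\psi$,
$$s^{-n}\int\psi(d_x/s)\,d\nu_x=-2s\,\partial_s\Big(s^{-n}\int\psi(d_x/s)\,d\mathcal H^n\Big)+O(s^2).$$
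Set $\Lambda(x,r)=r^{-n}\nu_x(B_{20r}(x))+r^2$. Integrating against $ds/s$ gives
$$\sum_{l\ge0}\Lambda(x,2^{-l})\le C.\tag{7.1}$$

The next lemma is a local version of the sharp Poisson estimate in [CJN].

**Lemma 7.1.** Let $r\le1$ and $d(x,y)\le10r$. Suppose that $B_{2cr}(y)$ is smooth, with $|\mathrm{Rm}|\le Cr^{-2}$ and injectivity radius at least $2cr$ at $y$. Let $f_x$ solve $\Delta f_x=2n$ on $B_{cr}(y)$, with boundary values $d_x^2$. Then
$$r^2|\mathrm{Rm}(\nabla f_x,\cdot,\cdot,\cdot)|^2(y)\le C\Lambda(x,r).$$

*Proof.* Rescale to $r=1$, and write $f=f_x$ and $\Lambda=\Lambda(x,r)$. The measure $\Delta(f-d_x^2)$ has total variation at most $C\Lambda$. The Dirichlet estimate for measure data gives $\|f-d_x^2\|_{W^{1,1}}\le C\Lambda$.

Since $|\nabla d_x^2|^2=4d_x^2$, and both gradients are bounded in the interior, $|\nabla f|^2-4f$ has interior $L^1$ norm at most $C\Lambda$. Bochner's formula reads
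$$\tfrac12\Delta(|\nabla f|^2-4f)=|\nabla^2f-2g|^2+\mathrm{Ric}(\nabla f,\nabla f).$$
Thus $\int|\nabla^2f-2g|^2\le C\Lambda$ on a smaller ball.

On an Einstein manifold, $\nabla^2f-2g$ lies in the kernel of the Lichnerowicz Laplacian. Interior estimates give $|\nabla^3f|^2(y)\le C\Lambda$. Commuting derivatives proves the lemma. ∎

### Neck regions

Take $\eta$ from Corollary 6.3, and let $\delta$ be small. By covering and rescaling, it suffices to treat a unit ball in which the lower Ricci bound is $-(n-1)\delta^2$ and Corollary 6.3 applies at all scales up to one.

We use the Neck Decomposition and Neck Structure Theorems [CJN, §2]. They cover this ball, up to a null set, by balls $B_{r_b}(x_b)$ whose doubles are $(k+1,2\eta)$-symmetric and by sets $\mathcal N_a\cap B_{r_a}(x_a)$, with
$$\sum_ar_a^k+\sum_br_b^k\le C(\delta).\tag{7.2}$$
After rescaling to $r_a=1$, a neck has the form
$$\mathcal N=B_2(x_a)\setminus\bigcup_{x\in\mathcal C}\overline B_{r_x}(x).$$
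Here $\mathcal C\ni x_a$ is closed, $r_x\ge0$ is $\delta$-Lipschitz, and the balls $B_{\tau^2r_x}(x)\subset B_2(x_a)$ are disjoint, where $\tau=10^{-10n}\omega_n$. For $x\in\mathcal C$:

- **(N1)** The volume ratio varies by at most $\delta^2$ between the radii $\delta r_x$ and $1/\delta$.
- **(N2)** If $r_x\le s\le1$ and $B_{2s}(x)\subset B_2(x_a)$, then $B_s(x)$ is $(k,\delta^2)$-symmetric but not $(k+1,\eta)$-symmetric. Its approximate spine lies within $\tau s$ of $\mathcal C$.
- **(N3)** For the same balls, the measure $\mathfrak m=\sum_{r_x>0}r_x^k\delta_x+\mathcal H^k|_{\{r_x=0\}}$ satisfies $C^{-1}s^k\le\mathfrak m(B_s(x))\le Cs^k$.

Each $b$-ball contributes at most $Cr_b^k$ to $\int|\mathrm{Rm}|^2$, by Corollary 6.3. By (7.2) and scaling, it remains to prove
$$\int_{\mathcal N\cap B_1(x_a)}|\mathrm{Rm}|^2\le C.\tag{7.3}$$

Let $y\in\mathcal N\cap B_1(x_a)$ and $r=d(y,\mathcal C)$. If $r\le1/5$, let $x$ be a nearest point of $\mathcal C$ and put $s=2r$. Otherwise put $x=x_a$ and $s=1$. In both cases $y\in B_s(x)$, $r\le s\le5r$, and (N2) applies.

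Choose $x_0,\dots,x_k\in\mathcal C$ within $\tau s$ of the points $0,\frac s2e_1,\dots,\frac s2e_k$ of the approximate spine. Put $U_j=\mathcal C\cap B_{\tau s}(x_j)$. Then $\mathfrak m(U_j)\ge cr^k$. This follows from (N3) if $r_{x_j}\le\tau s$, and from the atom at $x_j$ otherwise.

**Claim.** For sufficiently small $\delta$, the hypotheses of Lemma 7.1 hold at $y$ with uniform constants. Moreover, for all $z_j\in U_j$, the $n-3$ vectors $r^{-1}\nabla f_{z_j}(y)$ are uniformly linearly independent.

*Proof.* Take counterexamples with $\delta\to0$, and rescale to $s=1$. By (N1) and (N2), the limit is a cone $\mathbb R^k\times C(Y)\in\mathfrak C$ with no further Euclidean factor. Its vertices therefore form exactly the spine $\mathbb R^k$.

Since the spine lies within $\tau$ of the centers and $r\ge1/5$, the limit of $y$ has distance $\varrho\ge1/10$ from the spine. It is regular by Proposition 6.2. Proposition 5.1 then gives the first assertion, and smooth convergence near $y$. Fix the resulting constant $c$.

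By (N1), the $z_j$ converge to vertices, and hence to affinely independent points of the spine. For a vertex, $\Delta d_{z_j}^2=2n$. Thus $f_{z_j}\to d_{z_j}^2$ smoothly near $y$. If $y'$ is the projection of $y$ to the spine, the limiting gradients are
$$2(y'-z_j,\ \varrho\,\partial_\varrho),\qquad j=0,\dots,k.$$
These are linearly independent. ∎

An algebraic curvature tensor with zero Ricci contraction and an $(n-3)$-dimensional null space vanishes, because Ricci determines curvature in dimension three. Hence the claim and Lemma 7.1 give
$$r^4|\mathrm{Rm}|^2(y)\le C\sum_j\Lambda(z_j,r).$$
The contribution of the Einstein constant is absorbed by the term $r^2$ in $\Lambda$.

Average over $z_j\in U_j$, and note that $U_j\subset B_{7/4}(x_a)$. If $2^{-l-1}<r\le2^{-l}$, then, because $k+4=n$,
$$|\mathrm{Rm}|^2(y)\le C2^{ln}\int_{B_{10\cdot2^{-l}}(y)\cap B_{7/4}(x_a)}\Lambda(z,2^{-l})\,d\mathfrak m(z).$$
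Integrate in $y$ and sum over $l$. By Fubini's theorem, (7.1) and (N3),
$$\int_{\mathcal N\cap B_1(x_a)}|\mathrm{Rm}|^2\le C\int_{B_{7/4}(x_a)}\sum_l\Lambda(z,2^{-l})\,d\mathfrak m(z)\le C.$$
This proves (7.3) and completes the proof of Theorem 1. ∎
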